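# Exponential mixing for hyperbolic contact flows with singularities in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Baladi and Liverani proved exponential decay of correlations for ergodic piecewise cone hyperbolic contact flows in dimension three. We prove it in every dimension, on each of finitely many ergodic components, with no bunching condition and under a weaker complexity condition. The proof also applies to contact flows over Young towers with unbounded derivatives. This gives exponential mixing for finite-horizon dispersing billiard flows in higher dimensions, under the complexity hypothesis of Bálint and Tóth, and for planar tables with corners. The main tool is a bilinear oscillatory estimate for two families of Lagrangian discs that needs no regularity transverse to the discs.

## 1. Results

### 1.1 Previous work

Exponential mixing for smooth Anosov flows was proved by Dolgopyat [D] for $C^1$ foliations, by Liverani [L] for contact flows (see also [T]), and by Tsujii and Zhang [TZ] for mixing flows in dimension three. For flows with singularities, the best results I know are the following.

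* Baladi and Liverani [BL, Theorem 1.1] treat piecewise $C^2$ cone hyperbolic contact flows in **dimension three**. They assume ergodicity, transversality, and subexponential complexity in both time directions. They leave higher dimensions open and note that their method would need bunching there.
* Baladi, Demers and Liverani [BDL] treat **planar** finite-horizon Sinai billiard flows with smooth scatterers. See [S] for a recent survey.
* For flows over Young towers, exponential mixing is known when the stable foliation is smooth [BV, AGY, AM]. For general contact flows over towers with exponential tails, the known rate is superpolynomial, for observables smooth along the flow [M, BBM].

In higher dimensions, exponential mixing is known for piecewise hyperbolic *maps* [C1] and, under a complexity hypothesis, for dispersing billiard *maps* [BT].

### 1.2 Setting

We describe flows by their Poincaré maps. Let $X$ be a Riemannian manifold of dimension $2d$. Let $\lambda$ be a $C^1$ one-form with $d\lambda$ nondegenerate and locally Lipschitz. Assume that $\lambda$ and $d\lambda$ are bounded and that $|(d\lambda)^d|$ normalises to a probability measure $\nu$.

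Let $D\subset X$ be open and of full measure. Let $f:D\to X$ be injective and $C^1$, and let $\tau:D\to(0,\infty)$ be bounded and $C^1$, with
$$f^*\lambda-\lambda=d\tau. \tag{1.1}$$
The suspension flow $\Phi_t$ on $M=\{(z,t):0\le t<\tau(z)\}$ is the Reeb flow of $dt+\lambda$. We call it a *contact suspension*. It preserves the probability measure $\mu$ proportional to $\nu\times dt$.

For $0<\gamma\le1$ put
$$\|\psi\|_\gamma=\sup|\psi|+\sup\frac{|\psi(z,t)-\psi(z',t')|}{(d_D(z,z')+|t-t'|)^\gamma},$$
where $d_D$ is the path distance in $D$. Jumps at the section are allowed. In the applications, this norm is bounded by a multiple of the usual Hölder norm on the phase space.

An invariant probability measure $\mu_*$ is *exponentially mixing* if for each $\gamma$ there are $C,c>0$ such that
$$\Big|\int\psi_1\cdot\psi_2\circ\Phi_t\,d\mu_*-\int\psi_1\,d\mu_*\int\psi_2\,d\mu_*\Big|\le Ce^{-ct}\|\psi_1\|_\gamma\|\psi_2\|_\gamma\qquad(t\ge0).$$

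A contact suspension is *piecewise cone hyperbolic* if the following hold.

**(H1)** $X$ is a relatively compact open subset of a larger manifold, to which the metric and $\lambda$ extend. The set $D$ is a disjoint union of finitely many open sets $D_k$. Each $f|_{D_k}$ extends to a $C^2$ diffeomorphism from a neighbourhood of $\overline{D_k}$ onto its image.

**(H2)** There are fields of closed cones $C^u$ on $\overline X$ and $C^s$ on $f(D)$, each cone having a $d$-plane in its interior. The field $C^u$ is continuous. Wherever defined, $Df\,C^u\subset C^u$ and $Df^{-1}C^s\subset C^s$. For some $c_0>0$ and $\Lambda,\Lambda_s>1$,
$$|Df^nv|\ge c_0\Lambda^n|v|\ \ (v\in C^u),\qquad |Df^{-n}v|\ge c_0\Lambda_s^n|v|\ \ (v\in C^s).$$

**(H3)** Each $\partial D_k$ lies in a finite union of compact $C^1$ hypersurfaces which, at their points in $\overline{D_k}$, are transverse to every $d$-plane in $C^u$.

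For $\mathbf k=(k_0,\dots,k_{n-1})$ let $D_{\mathbf k}=\bigcap_{j<n}f^{-j}D_{k_j}$. The *complexity* is $\mathcal K_n=\max_z\#\{\mathbf k:z\in\overline{D_{\mathbf k}}\}$.

### 1.3 New results

**Theorem A.** *Let $\Phi_t$ be a piecewise cone hyperbolic contact suspension of any dimension $2d+1$, with*
$$\limsup_{n\to\infty}\mathcal K_n^{1/n}<\Lambda. \tag{1.2}$$
*Then $\mu$ has finitely many ergodic components, and each is exponentially mixing.*

To recover [BL, Theorem 1.1], reverse time. Take for $f$ the inverse of their Poincaré map and for $-\lambda$ the restriction of their contact form. Project their cones to the section, where the transversality condition is imposed. Then $\mathcal K_n$ is their $D^e_n$.

Theorem A thus removes the restriction on dimension without introducing bunching. It also drops ergodicity and the condition on their other complexity $D^b_n$, and it allows $D^e_n$ to grow exponentially.

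*Example.* Let $\mathsf K$ be any real positive definite symmetric $d\times d$ matrix. On $X=(0,1)^{2d}$ put
$$f(q,p)=(q+p+\mathsf Kq,\ p+\mathsf Kq)\bmod 1,\qquad \lambda=p\cdot dq.$$
The branches are symplectic with convex domains, so (1.1) has a positive solution $\tau$. The linear part is hyperbolic, and its unstable space projects isomorphically to both the $q$-space and the $p$-space. Thin cones therefore satisfy (H2) and (H3). At most $O(n)$ singular hyperplanes of $f^n$ pass through a point, so $\mathcal K_n=O(n^{2d})$. Theorem A applies. The bunching condition of [BL] fails when the eigenvalues of $\mathsf K$ are far apart.

**Theorem B.** *The billiard flow is exponentially mixing for Liouville measure in each of the following cases.*

*(a) Finite-horizon dispersing billiards on a flat torus of any dimension, with disjoint $C^3$ scatterers of positive curvature, that satisfy the subexponential complexity hypothesis of [BT].*

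*(b) Planar dispersing billiards with corner points, no cusps and bounded horizon, as in [DT].*

The hypothesis in (a) is the one under which exponential mixing is known for the collision map. We do not verify it for any particular table.

Both theorems follow from an abstract result, Theorem C, proved in Sections 2–4. Section 5 deduces Theorem B from published tower constructions. Section 6 deduces Theorem A using only standard local hyperbolic theory.

The twisted operator scheme is Dolgopyat's [D]. The use of the contact form near the scale $|b|^{-1/2}$ comes from [L, T]. Related uncertainty principles and linearisations appear in [DJ, Kh]. The main new ingredient is Proposition 3.1.

Constants $C,c>0$ and $\theta\in(0,1)$ may change from line to line.

## 2. Bernoulli models

A family of embedded $C^1$ discs of dimension $d$ is *regular* if:

* the discs lie in a fixed compact subset of $X$;
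* they are uniformly bi-Lipschitz images of the closed unit ball;
* along each disc the tangent plane is Lipschitz, with a uniform constant.

Let $\mathcal A$ be a countable alphabet. Write points of $\Sigma=\mathcal A^{\mathbb Z}$ as $\omega=(y,x)$, with past $y=(\omega_n)_{n<0}$ and future $x=(\omega_n)_{n\ge0}$. The shift is $\sigma(y,ax)=(ya,x)$. A probability vector $(p_a)$ defines a Bernoulli measure $\mathbb P=\mathbb P^-\times\mathbb P^+$.

Let $\nu_*\le C\nu$ be an $f$-invariant probability measure. A *Bernoulli model* for $\nu_*$ consists of $(p_a)$, integers $R_a\ge1$, and measurable regular families of discs $(U_y)$ and $(S_x)$, with the following properties.

**(M1)** $U_y$ meets $S_x$ in exactly one point $\pi(y,x)$, at an angle bounded below.

**(M2)** For all $n\ge0$, $f^n$ is defined on $S_x$ and $f^{-n}$ is defined on $U_y$. Their derivatives along these discs have norm at most $C\theta^n$.

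**(M3)** $f^{R_a}\pi(y,ax)=\pi(ya,x)$, $\ f^{R_a}S_{ax}\subset S_x$, and $f^{-R_a}U_{ya}\subset U_y$.

**(M4)** $\sum_ap_ae^{cR_a}<\infty$ for some $c>0$, and $\nu_*$ is proportional to $\sum_{j\ge0}f^j_*\pi_*(\mathbb P|_{\{R_{\omega_0}>j\}})$.

**(M5)** The union of the discs $U_y$ meeting any given ball of radius $\rho$ has $\nu$-measure at most $C\rho^d$. The same holds for the discs $S_x$.

The map $\pi$ need not be injective.

**Theorem C.** *If $\nu_*$ has a Bernoulli model, then its suspension $\mu_*$ is exponentially mixing.*

We record two consequences of the definition. First, (M4) gives $\pi_*\mathbb P\le C\nu$. By (M5), for every ball $\mathsf B$ of radius $\rho$,
$$\mathbb P^-\{y:U_y\cap \mathsf B\ne\emptyset\}+\mathbb P^+\{x:S_x\cap \mathsf B\ne\emptyset\}\le C\rho^d. \tag{2.1}$$

Second, let $v\in T_zU_y$ and $v'\in T_zU_{y'}$. Then $d\lambda(v,v')=d\lambda(Df^{-n}v,Df^{-n}v')\to0$. Hence each $U_y$ is Lagrangian, and **two discs $U_y,U_{y'}$ never intersect transversally**. The same holds for the $S_x$.

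In particular, $\lambda$ has a primitive $\alpha_y$ on $U_y$ and a primitive $\beta_x$ on $S_x$. Fix $(y^0,x^0)\in\Sigma$ and normalise by $\alpha_y(\pi(y,x^0))=\beta_x(\pi(y^0,x))=0$. Define
$$\chi^-(y,x)=\alpha_y(\pi(y,x)),\qquad \chi^+(y,x)=\beta_x(\pi(y,x)),\qquad H=\chi^--\chi^+.$$
The function $H$ is the temporal distance function.

## 3. The oscillatory estimate

For $b\in\mathbb R$ let
$$\mathcal N(b)=\sup_{|u|,|v|\le1}\Big|\iint e^{ibH(y,x)}u(y)v(x)\,d\mathbb P^-(y)\,d\mathbb P^+(x)\Big|,$$
where $u$ and $v$ are measurable. Note that $\mathcal N(-b)=\mathcal N(b)$.

**Proposition 3.1.** *For all $b\neq0$, we have $\mathcal N(b)\le C|b|^{-1/14}$ and $\mathcal N(b)<1$.*

*Proof.* The second claim follows from the first. If $\mathcal N(b)=1$, there are $u_k,v_k$ with $e^{ibH}u_kv_k\to1$ in probability. Taking powers gives $\mathcal N(nb)=1$ for every $n\geq1$, a contradiction.

For the first claim, let $b$ be large and put
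$$r=b^{-3/7},\qquad T=br^2=r^{-1/3}=b^{1/7}.$$

**Step 1: localisation.** On the compact set containing the discs, take a partition of unity by $O(r^{-2d})$ functions $\phi_j\geq 0$. Choose $\phi_j$ supported in a ball $\mathsf B_j$ of radius $r$, with $|D^k\phi_j|\le C_kr^{-k}$. Insert $\sum_j\phi_j(\pi(y,x))$ into the integral.

In the $j$-th term, discard the discs whose boundary comes within $r^{1/3}$ of $\mathsf B_j$. The $t$-neighbourhood of $\partial U_y$ is covered by $O(t^{1-d})$ balls of radius $t$. By (2.1), $S_x$ meets it with probability $O(t)$. The same holds with the two families exchanged, so the total error is $O(r^{1/3})$.

Sort the remaining discs that meet $\mathsf B_j$ into boundedly many classes, so that within a class the tangent planes in $\mathsf B_j$ differ by less than a small fixed angle. Fix a class $Y$ of pasts and a class $Z$ of futures such that some pair of their discs meets in $\mathsf B_j$. It suffices to bound the contribution of $(j,Y,Z)$ by $Cr^{2d}T^{-1/2}$.

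**Step 2: affine approximation.** Take coordinates $(\xi,\eta)\in\mathbb R^d\times\mathbb R^d$ centred at the intersection point of this pair. Arrange that the two tangent planes there are $\{\eta=0\}$ and $\{\xi=0\}$, and that $d\lambda=\sum d\eta_i\wedge d\xi_i$ at the origin. By (M1), such coordinates are obtained from a fixed finite atlas by affine maps whose linear parts and their inverses are uniformly bounded.

For $y\in Y$, the disc $U_y$ contains a graph $\eta=G_y(\xi)$ over $|\xi|\le cr^{1/3}$, with $DG_y$ uniformly Lipschitz. Since the disc is Lagrangian, $DG_y(0)=A_y+O(r)$ with $A_y$ symmetric. Thus
$$G_y(r\xi)=r(p_y+A_y\xi)+O\big(r^2(1+|\xi|^2)\big),\qquad |p_y|\le C,\quad\|A_y\|\le\tfrac12. \tag{3.1}$$
Likewise, for $x\in Z$, the rescaled disc $S_x$ is approximated by $\xi=q_x+B_x\eta$, with $B_x$ symmetric and $\|B_x\|\le\frac12$.

By (2.1), the measures $m=r^{-d}\mathbb P^-|_Y$ and $m'=r^{-d}\mathbb P^+|_Z$ have bounded mass. We need two facts about $Y$. Their analogues for $Z$ have the same proofs.

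*(i) For $|\xi|\le T$ and any $\eta$, we have $m\{y:|p_y+A_y\xi-\eta|\le1/T\}\le CT^{-d}$.*

The error in (3.1) is $O(r^2T^2)=O(r/T)$. So all these discs meet one ball of radius $Cr/T$, and (2.1) applies.

*(ii) For $y,y'\in Y$, the matrix $A_y-A_{y'}$ has an eigenvalue of modulus at most $C/T$.*

Put $\Delta=G_y-G_{y'}$, so that $|\Delta(0)|\le Cr$. Suppose that all singular values of $D\Delta(0)$ exceed $C_1\sqrt r$, with $C_1$ large. Then $\xi\mapsto\xi-D\Delta(0)^{-1}\Delta(\xi)$ maps the ball $|\xi|\le\sqrt r$ into itself, with derivative of norm at most $\frac12$. Its fixed point is a transverse intersection of $U_y$ and $U_{y'}$, which is impossible. Since $\sqrt r\le1/T$, this proves (ii).

**Step 3: the phase.** Put
$$\Psi(\xi,\eta)=p_y\cdot\xi+\tfrac12A_y\xi\cdot\xi+q_x\cdot\eta+\tfrac12B_x\eta\cdot\eta-\xi\cdot\eta.$$
Its Hessian $\Psi''$ differs by at most $\frac12$ in norm from that of $-\xi\cdot\eta$. It therefore has signature zero and inverse of norm at most $2$. The critical point $\zeta=\zeta(y,x)$ of $\Psi$ is the intersection of the two affine planes. Hence $\pi(y,x)=r\zeta+O(r^2)$.

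The homotopy formula of the Poincaré lemma gives
$$\lambda=\eta\cdot d\xi+dh+O(|\xi|^2+|\eta|^2)$$
for some function $h$. Integrate this along the discs. At points $(r\xi,r\eta)$ of the respective discs, with $\xi,\eta$ bounded, we get
$$\alpha_y=c_y+h+r^2\big(p_y\cdot\xi+\tfrac12A_y\xi\cdot\xi\big)+O(r^3),$$
$$\beta_x=c'_x+h+r^2\big(\xi\cdot\eta-q_x\cdot\eta-\tfrac12B_x\eta\cdot\eta\big)+O(r^3).$$
Therefore $bH=bc_y-bc'_x+T\Psi(\zeta)+O(Tr)$. Absorb the first two terms into $u$ and $v$. The contribution of $(j,Y,Z)$ becomes $r^{2d}(I+O(Tr))$, where
$$I=\iint\phi_j(r\zeta)\,e^{iT\Psi(\zeta)}u(y)v(x)\,dm\,dm'.$$
Since $Tr=T^{-2}$, it remains to prove $|I|\le CT^{-1/2}$.

**Step 4: separation of variables.** Stationary phase for a quadratic phase gives, uniformly in $y$ and $x$,
$$\Big(\frac T{2\pi}\Big)^d\int_{\mathbb R^{2d}}e^{iT\Psi(z)-|z|^2/4}\,dz=|\det\Psi''|^{-1/2}e^{-|\zeta|^2/4}e^{iT\Psi(\zeta)}+O(T^{-1}).$$
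Use this to substitute for $e^{iT\Psi(\zeta)}$ in $I$. The resulting amplitude is $\phi_j(r\zeta)|\det\Psi''|^{1/2}e^{|\zeta|^2/4}$. It is a smooth function of $(p,A,q,B)$ near a fixed compact set, with derivatives bounded independently of $b$ and $j$.

Cut this function off and expand it in a Fourier series. The coefficients have uniformly bounded $\ell^1$ norm. Each exponential is a function of $y$ times a function of $x$, so it can be absorbed into $u$ and $v$. Consequently, by Plancherel's theorem,
$$|I|\le CT^d\sup_{u,v}\Big|\iint F(\xi)\tilde F(\eta)e^{-iT\xi\cdot\eta}\,d\xi\,d\eta\Big|+\frac CT\le CT^{d/2}\sup_{u,v}\|F\|_2\|\tilde F\|_2+\frac CT. \tag{3.2}$$
Here
$$F(\xi)=e^{-|\xi|^2/4}\int u(y)\,e^{iT(p_y\cdot\xi+\frac12A_y\xi\cdot\xi)}\,dm(y),$$
and $\tilde F$ is defined in the same way from $v,q_x,B_x,m'$.

**Step 5: a Gaussian identity.** For a symmetric matrix $A$ and a vector $p$,
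$$\Big|\int e^{-|\xi|^2/2+iT(p\cdot\xi+\frac12A\xi\cdot\xi)}d\xi\Big|=\det(1+T^2A^2)^{1/4}\int e^{-|\xi|^2/2-T^2|p+A\xi|^2/2}\,d\xi. \tag{3.3}$$
To check this, diagonalise $A$. In one dimension both sides equal
$$\sqrt{2\pi}\,(1+T^2A^2)^{-1/4}\exp\Big(-\frac{T^2p^2}{2(1+T^2A^2)}\Big).$$

Expand $\|F\|_2^2$ and apply (3.3) with $p=p_y-p_{y'}$ and $A=A_y-A_{y'}$. By (ii), the determinant factor is at most $CT^{(d-1)/2}$. By (i), summed over a grid of mesh comparable to $1/T$,
$$\int e^{-T^2|p+A\xi|^2/2}\,dm(y')\le CT^{-d}\qquad(|\xi|\le T).$$
The region $|\xi|>T$ contributes $O(e^{-T^2/4})$. Thus $\|F\|_2^2\le CT^{-(d+1)/2}$, and the same holds for $\tilde F$. Now (3.2) gives $|I|\le CT^{-1/2}$. ∎

## 4. Proof of Theorem C

### 4.1 The roof function

Write $\tau_n=\sum_{j<n}\tau\circ f^j$ and $\hat\tau(\omega)=\tau_{R_{\omega_0}}(\pi\omega)$. By (M3) and (M4), $(\Phi_t,\mu_*)$ is a factor of the suspension of $(\sigma,\mathbb P)$ with roof $\hat\tau$. In particular, it is ergodic.

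If $f^n$ is defined on a curve $\Gamma$ from $z$ to $z'$, then (1.1) gives
$$\tau_n(z')-\tau_n(z)=\int_{f^n\Gamma}\lambda-\int_\Gamma\lambda. \tag{4.1}$$

Suppose that $\omega=(y,x)$ and $\omega'=(y',x')$ agree on $[-k,k]$, and let $R=R_{\omega_0}$. By (M2) and (M3), we can join $\pi\omega$ to $\pi\omega'$, through $\pi(y',x)$, by a curve whose images under $f^j$, $0\le j\le R$, are defined and have length at most $C\theta^k$. Hence
$$d_D(f^j\pi\omega,f^j\pi\omega')\le C\theta^k\ \ (j<R),\qquad|\tau_j(\pi\omega)-\tau_j(\pi\omega')|\le C\theta^k\ \ (j\le R). \tag{4.2}$$

Letting $n\to\infty$ in (4.1), along stable and unstable discs, gives
$$\chi^+(y,x)=\sum_{n\ge0}\big[\hat\tau(\sigma^n(y^0,x))-\hat\tau(\sigma^n(y,x))\big],$$
$$\chi^-(y,x)=\sum_{n\ge1}\big[\hat\tau(\sigma^{-n}(y,x))-\hat\tau(\sigma^{-n}(y,x^0))\big].$$
So $\chi^\pm$ are bounded. Splitting the sums at $n=k/2$ shows that they vary by at most $C\theta^{k/2}$ between sequences agreeing on $[-k,k]$. We now increase $\theta$ to absorb this square root and the exponent $\gamma$, and then keep it fixed.

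The two series show that $\varphi=\hat\tau+\chi^+-\chi^+\circ\sigma$ depends only on $x$, and that $\varphi^-=\hat\tau+\chi^--\chi^-\circ\sigma$ depends only on $(y,x_0)$. Moreover $\varphi=\varphi^-+H\circ\sigma-H$. With $\varphi_n=\sum_{j<n}\varphi\circ\sigma^j$, it follows that
$$\varphi_n(\sigma^{-n}(y,x))=H(y,x)+c_n(y)+O(\theta^n) \tag{4.3}$$
for some real function $c_n$. Also $|\varphi(ax)|\le CR_a$ and $\int\varphi=\int\hat\tau>0$.

### 4.2 Twisted operators

For a function $u$ of the future, let $|u|_\theta$ be the least constant such that $|u(x)-u(x')|\le|u|_\theta\theta^k$ whenever $x,x'$ share their first $k\ge0$ symbols. On the Banach space with norm $\|u\|=\|u\|_\infty+|u|_\theta$, define
$$\mathcal L_su(x)=\sum_ap_ae^{-s\varphi(ax)}u(ax).$$
By (M4), this family is holomorphic in a strip around the imaginary axis.

Put $\Theta(\delta)=\sum_ap_a\sup_xe^{\delta|\varphi(ax)|}$, which tends to $1$ as $\delta\to0$. For a word $w$ of length $n$ we have $|\varphi_n(w\,\cdot)|_\theta\le C$. Therefore, for $|\operatorname{Re}s|\le\delta$,
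$$\|\mathcal L_s^nu\|_\infty\le\Theta^n\|u\|_\infty,\qquad|\mathcal L_s^nu|_\theta\le\Theta^n\big(C|s|\,\|u\|_\infty+\theta^n|u|_\theta\big). \tag{4.4}$$

**Lemma 4.1.** *For some $\delta>0$, the family $(1-\mathcal L_s)^{-1}$ is meromorphic on $|\operatorname{Re}s|\le\delta$. Its only pole is a simple pole at $0$, and its norm is at most $C|s|^C$ for $|\operatorname{Im}s|\ge1$.*

*Proof.* We have $\mathcal L_{ib}^nu(x)=\int(e^{-ib\varphi_n}u)(\sigma^{-n}(y,x))\,d\mathbb P^-(y)$. Insert (4.3), and replace $x$ by $x^0$ in the argument of $u$. This gives
$$\|\mathcal L_{ib}^nu\|_{L^1}\le\mathcal N(b)\|u\|_\infty+C\theta^n\big(|b|\|u\|_\infty+|u|_\theta\big).$$
For any $v$ we have $|\mathcal L_{ib}^nv|\le\mathcal L_0^n|v|\le\|v\|_{L^1}+\theta^n|v|_\theta$. Together with (4.4), this yields
$$\|\mathcal L_{ib}^{2n}u\|_\infty\le\mathcal N(b)\|u\|_\infty+C\theta^n\big(|b|\|u\|_\infty+|u|_\theta\big). \tag{4.5}$$

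*Large $|b|$.* Use the norm $\|u\|_b=\|u\|_\infty+|u|_\theta/|b|$, and take $n=\lceil2\log|b|/\log(1/\theta)\rceil$. By Proposition 3.1, (4.4) and (4.5),
$$\|\mathcal L_{ib'}^{3n}\|_b\le C|b|^{-1/14}\qquad(|b'-b|\le1).$$
On a disc of small fixed radius about $ib$, the function $\log\|\mathcal L_s^{3n}\|_b$ is subharmonic, and by (4.4) it is at most $C\log|b|$. Apply the two-constants theorem in each half-disc. The harmonic measure of the vertical diameter, seen from $a+ib$, tends to $1$ as $a\to0$.

Hence there are $\delta,b_0>0$ such that $\|\mathcal L_{a+ib}^{3n}\|_b\le\frac12$ for $|a|\le\delta$ and $|b|\ge b_0$. The Neumann series and (4.4) give the polynomial bound.

*Fixed $b\ne0$.* By (4.4) and (4.5), the action of $\mathcal L_{ib}^{2n}$ on the pair $(\|u\|_\infty,|u|_\theta)$ is dominated by a nonnegative matrix that tends to
$$\begin{pmatrix}\mathcal N(b)&0\\C|b|&0\end{pmatrix}$$
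as $n\to\infty$. Since $\mathcal N(b)<1$, the spectral radius of $\mathcal L_{ib}$ is less than $1$.

*Near $0$.* We have $\|\mathcal L_0^nu-\int u\|\le C\theta^n\|u\|$. So $\mathcal L_s$ has a simple leading eigenvalue $1-s\int\varphi+O(s^2)$, and the rest of its spectrum stays inside a disc of radius less than $1$.

Compactness of $[-b_0,b_0]$ completes the proof, after decreasing $\delta$. ∎

### 4.3 Correlations

Let $\|\psi_1\|_\gamma,\|\psi_2\|_\gamma\le1$ and $\mathcal C(t)=\int\psi_1\cdot\psi_2\circ\Phi_t\,d\mu_*$. Put $\psi_i(\omega,u)=\psi_i(\Phi_u(\pi\omega,0))$ for $0\le u<\hat\tau(\omega)$, and $\psi_i(\omega,u)=0$ otherwise. For $t\ge0$,
$$\mathcal C(t)\int\hat\tau\,d\mathbb P=\sum_{n\ge0}\mathcal C_n(t),\qquad\mathcal C_n(t)=\iint\psi_1(\omega,u)\,\psi_2(\sigma^n\omega,u+t-\hat\tau_n(\omega))\,du\,d\mathbb P,$$
where $\hat\tau_n=\sum_{j<n}\hat\tau\circ\sigma^j$.

The term $\mathcal C_0(t)$ is exponentially small by (M4). The sum $\tilde{\mathcal C}=\sum_{n\ge1}\mathcal C_n$ is bounded and vanishes for $t\le0$. Its Laplace transform, for small $\operatorname{Re}s>0$, is
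$$\sum_{n\ge1}\int e^{-s\varphi_n}\,v_s\cdot w_s\circ\sigma^n\,d\mathbb P, \tag{4.6}$$
where
$$v_s(\omega)=\int e^{s(u+\chi^+(\omega))}\psi_1(\omega,u)\,du,\qquad w_s(\omega)=\int e^{-s(u+\chi^+(\omega))}\psi_2(\omega,u)\,du.$$

If $\omega,\omega'$ agree on $[-k,k]$, then applying (4.2) to each of the $R_{\omega_0}$ flights gives
$$\int|\psi_i(\omega,u)-\psi_i(\omega',u)|\,du\le CR_{\omega_0}\theta^k.$$
Freeze the coordinates outside $[-j,j]$ and telescope. This gives $v_s=\sum_{j\ge0}v_s^j$ and $w_s=\sum_{j\ge0}w_s^j$, where $v_s^j,w_s^j$ are holomorphic in $s$, depend only on the coordinates in $[-j,j]$, and satisfy
$$|v_s^j|+|w_s^j|\le C(1+|s|)R_{\omega_0}e^{C\delta R_{\omega_0}}\theta^j\qquad(|\operatorname{Re}s|\le\delta).$$
Take $\delta$ small compared with the exponent in (M4), and so that $\Theta\theta<1$.

Consider the term of (4.6) with indices $n,j,k$. If $1\le n\le j+k$, independence of the symbols bounds it by $C(1+|s|)^2(\Theta\theta)^{j+k}$.

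If $n>j+k$, only $v_s^j$ depends on the past, so we may replace it by $\bar v_s^j=\int v_s^j\,d\mathbb P^-$. The sum of these terms over $n>j+k$ is then
$$\int(1-\mathcal L_s)^{-1}\big(\mathcal L_s^{j+1}\bar v_s^j\big)\cdot e^{-s\varphi_k}\,w_s^k\circ\sigma^k\,d\mathbb P^+.$$
This rearrangement is valid near small positive real $s$, where $\mathcal L_s$ has spectral radius less than $1$. Since $\bar v_s^j$ depends only on $x_0,\dots,x_j$,
$$\|\mathcal L_s^{j+1}\bar v_s^j\|\le C(1+|s|)^2(\Theta\theta)^j,\qquad\|e^{-s\varphi_k}w_s^k\circ\sigma^k\|_{L^1}\le C(1+|s|)(\Theta\theta)^k.$$
Sum over $j,k$ and use Lemma 4.1. Then (4.6) extends meromorphically to $|\operatorname{Re}s|<\delta$, with at most a simple pole at $0$ and with polynomial growth.

Convolve $\tilde{\mathcal C}$ with a smooth probability density $h^{-1}\kappa(t/h)$ supported in $[-h,h]$, where $h\le1$. The Laplace transform of this density is $O((1+h|s|)^{-m})$ in the strip, for every $m$. We may therefore invert the transform and move the contour to $\operatorname{Re}s=-\delta/2$. The convolution equals a constant, independent of $h$, plus $O(h^{-C}e^{-\delta t/2})$.

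The points that cross the section within time $h$ have measure $O(h)$. Hence $|\mathcal C(t+h)-\mathcal C(t)|\le C|h|^\gamma$. Choosing $h=e^{-ct}$ with $c$ small shows that $\mathcal C(t)$ converges exponentially fast, with constants independent of $\psi_1,\psi_2$. By ergodicity, the limit is $\int\psi_1\,d\mu_*\int\psi_2\,d\mu_*$. ∎

## 5. Young towers and billiards

### 5.1 Regeneration

The next lemma is a form of Nummelin splitting. Korepanov [Ko] used this device to pass from towers to Bernoulli shifts.

Consider a strongly connected directed graph with finitely many vertices and countably many edges. Let $\Omega_i$ be the set of infinite paths from the vertex $i$, and let $m_i$ be a probability measure on $\Omega_i$. Suppose that each edge $a:i\to j$ carries an integer $R_a\geq1$ and a positive function $J_a$ on $\Omega_j$, with
$$m_i(aE)=\int_EJ_a\,dm_j,\qquad|\log J_a|_\theta\le C_0,\qquad\sum_ae^{c_1R_a}\sup J_a<\infty \tag{5.1}$$
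for some $c_1>0$. For a finite path $w$, let $R_w$ be the sum of $R_a$ over its edges.

**Lemma 5.1.** *For each vertex $o$ there is a probability vector $(p_w)$ on the nonempty loops at $o$ such that $\sum p_we^{cR_w}<\infty$ for some $c>0$, and $m_o$ is the law of a concatenation of independent loops with law $(p_w)$.*

*Proof.* Fix $0<\kappa<1-\theta$ and $C_1$ with $(C_0+\theta C_1)/(1-\kappa)\le C_1$. For finite paths from $o$, define recursively
$$\varrho_\emptyset=1,\qquad\tilde\varrho_{wa}(x)=J_a(x)\varrho_w(ax),\qquad\varrho_{wa}=\tilde\varrho_{wa}-p_{wa}.$$
Here $p_{wa}=\kappa\inf\tilde\varrho_{wa}$ if $wa$ ends at $o$, and $p_{wa}=0$ otherwise. By induction, $|\log\varrho_w|_\theta\le C_1$ and
$$m_o=\sum_{1\le|w|\le n}p_w\,w_*m_o+\sum_{|w|=n}w_*(\varrho_w\,m_{\mathrm{end}(w)}),$$
where $w_*$ denotes push-forward by $x\mapsto wx$.

Fix a nonempty path from each vertex to $o$. Along it, a definite fraction of the mass of $\varrho_w$ is removed. So the mass of the last sum decays exponentially in $n$. Thus $m_o=\sum p_w\,w_*m_o$, and iterating this identity gives the statement about the law.

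Finally, $\sum_{|w|=n}p_w\le Ce^{-cn}$, while (5.1) gives $\sum_{|w|=n}p_we^{c_1R_w}\le C^n$. Hölder's inequality gives the exponential moment with a smaller exponent. ∎

### 5.2 Young towers

**Corollary 5.2.** *Consider a contact suspension such that $f$ has a Young tower, in the sense of conditions (P1)–(P5) of [Y], with exponential tails and with SRB measure $\nu$. Suppose that the stable and unstable discs of its base form regular families satisfying (M2) and (M5). Then $\mu$ is exponentially mixing.*

*Proof.* We recall what Young's conditions provide. The base $\Lambda_0$ is the compact set of intersections of two families of discs satisfying (M1). It contains disjoint compact $s$-subsets $\Lambda_a$ that cover it up to a null set on each unstable disc. An iterate $f^{R_a}$ maps $\Lambda_a$ onto a $u$-subset and respects the discs. Nested intersections therefore assign a stable disc to each future and an unstable disc to each past, and (M3) holds.

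Fix an unstable disc $U$ and regard normalised Lebesgue measure on $U\cap\Lambda_0$ as a measure on futures. By Young's distortion and absolute continuity conditions and the tail bound, it satisfies (5.1) for a graph with one vertex [Y, §3].

Take the loops of Lemma 5.1 as the new alphabet. The formula in (M4) defines an ergodic invariant measure. Birkhoff averages of compactly supported continuous functions are constant along stable discs, so Lebesgue-almost every point of $U\cap\Lambda_0$ is generic for this measure. The same is true of the SRB measure $\nu$, so the two coincide. Theorem C applies. ∎

### 5.3 Proof of Theorem B

Let $X$ be the space of non-grazing collisions $(q,v)$ at smooth boundary points, with its Euclidean metric. Let $f$ be the collision map, $\tau$ the free flight time, and $\lambda=v\cdot dq$. Differentiating $q'=q+\tau v$ gives (1.1). So the billiard flow is a contact suspension.

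We use the following published results. For case (a) they are in [BT], with the regularity theory of [BCST]. For case (b) they are in [C2] and [CZ], with the required expansion estimate proved in [DT].

1. The collision map is uniformly hyperbolic. It has a Young tower with exponential tails whose SRB measure is $\nu$. The discs of the base are homogeneous local stable and unstable manifolds of fixed size.
2. These discs have uniformly bounded curvature.
3. Backward iterates have uniformly bounded distortion on homogeneous unstable manifolds. Consequently, the conditional measures of $\nu$ on the unstable discs of the base have densities bounded above and below. By time reversal, the same holds for the stable discs.

Only (M5) remains to be checked. Let $E$ be the union of the discs of one family that meet $\mathsf B(z,\rho)$, with $\rho$ small. By item 3, each of them gives conditional mass at least $c\rho^d$ to $\mathsf B(z,2\rho)$. Hence
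$$c\rho^d\,\nu(E)\le\nu(\mathsf B(z,2\rho))\le C\rho^{2d}.$$
This is (M5), and Corollary 5.2 applies. ∎

## 6. Proof of Theorem A

We construct Bernoulli models directly from (H1)–(H3) and (1.2). The strategy is that of Young [Y] and Chernov [C1]. We organise it with Whitney cubes, which suit $C^1$ singularities in any dimension.

### 6.1 Local hyperbolic theory

Embed the ambient manifold in a Euclidean space and use the induced metric. This only changes $c_0$. Let $g=f^N$, where $N$ is large and will be fixed in §6.2. Put $L=c_0\Lambda^N/2\ge4$.

Let $\mathcal S=\bigcup\partial D_{\mathbf k}$, the union being over words of length $N$, and let $\mathsf d(z)=\operatorname{dist}(z,\mathcal S)$. Define
$$G_\varepsilon=\{z:\mathsf d(g^nz)\ge\varepsilon2^{-n}\ \ \forall n\ge0\},\qquad G^-_\varepsilon=\{z:\mathsf d(g^{-n}z)\ge\varepsilon L^{-n}\ \ \forall n\ge1\}.$$
The set $G_\varepsilon$ is compact.

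A *cube* is a compact $C^2$ submanifold $Q\subset X$, tangent to $C^u$ and with curvature at most $B$, that is a graph of slope at most $1/10$ over a Euclidean $d$-cube of side $\ell(Q)\le\delta$. A probability density on $Q$ is *admissible* if its logarithm is $B'$-Lipschitz. Two points *travel together* during a time interval if their $g$-orbits use the same branches and stay $\delta_1$-close during it.

We use the following standard facts. They are the graph transform, distortion and absolute continuity theorems, applied to the sequence of extended $C^2$ branches along an orbit; see [KH, §6.2], [KS, Parts I–II] and [C1]. They hold for large $N$, suitable $B,B',\delta_1$ depending on $N$, and all sufficiently small $\delta\ll\delta_1$.

**(F1) Distortion.** The map $g$ preserves the curvature bound $B$ for manifolds tangent to $C^u$, and the Lipschitz bound $B'$ for logarithms of densities on them. For $z\in Q$, let $J_k(z)$ be the Jacobian of $g$ at $g^kz$ along $Dg^k(T_zQ)$. If $z,z'\in Q$ travel together up to time $n$, then for $k<n$,
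$$\operatorname{dist}(g^kz,g^kz')+|\log J_k(z)-\log J_k(z')|\le C2^{k-n}.$$

**(F2) Invariant manifolds.** For $\rho\le c\varepsilon$, each $z\in G_\varepsilon$ is the centre of a stable disc $W^s_\rho(z)\subset G_{\varepsilon/2}$ of radius $\rho$, on which $g^n$ contracts lengths by $2^{-n}$. These discs have bounded curvature, are uniformly transverse to $C^u$, and depend continuously on $z\in G_\varepsilon$. The disc $W^s_\rho(z)$ contains every point within $\rho/2$ of $z$ that travels with $z$ for all positive times.

Likewise, points of $G^-_\varepsilon$ have unstable discs $W^u_\rho(z)$. These are tangent to $C^u$, have bounded curvature, are contracted by $L^{-n}$ under $g^{-n}$, and have the corresponding property for negative times.

**(F3) Absolute continuity.** The holonomy $\mathrm{hol}$ between two cubes along these stable discs is injective and has Jacobian $\prod_{k\ge0}J_k(z)/J_k(\mathrm{hol}\,z)$. The logarithm of the $k$-th factor is $O(\theta^k)$. Holonomies along unstable discs, between uniformly transverse smooth discs, also have Jacobians bounded above and below.

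By (F3), the stable or unstable discs that meet a ball of radius $\rho$ cut each leaf of a smooth transverse foliation in a set of measure $O(\rho^d)$. Fubini's theorem then gives (M5) for both families.

We take $\delta$ so small that admissible densities vary by a factor of at most $2$. Below, $\Pr$ and $\mathbb E$ refer to any admissible density on the cube under discussion.

### 6.2 Growth of cubes

In this subsection $C,c$ are independent of $N$ until $N$ is fixed, and $C_N$ may depend on $N$.

Each point of $\overline X$ lies in at most $\mathcal K_N$ sets $\overline{D_{\mathbf k}}$. It therefore has a neighbourhood in which $\mathcal S$ is covered by the zero sets of at most $CN\mathcal K_N$ functions $h_i$ of class $C^1$. These are defining functions of the hypersurfaces in (H3), pulled back by branches of $f^j$ with $j<N$. By (H3) and cone invariance, $dh_i$ does not vanish identically on any $d$-plane in $C^u$.

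Take a finite cover by such neighbourhoods. For small $\delta$, each cube $Q$ lies in one of them, together with its $\delta$-neighbourhood. Normalise each $h_i$ so that its gradient along $Q$ is a unit vector at the centre of $Q$. For small $\delta$, this gradient varies by less than $1/10$ on $Q$. Put
$$\rho_Q(z)=\min\big\{\operatorname{dist}(z,\partial Q),\ \min_i|h_i(z)|\big\}.$$
This function is $2$-Lipschitz on $Q$, and
$$\rho_Q\le\ell(Q),\qquad\rho_Q\le C_N\mathsf d,\qquad\Pr\{\rho_Q\le t\}\le CN\mathcal K_N\,t/\ell(Q). \tag{6.1}$$
The last bound follows from Fubini's theorem, since each $h_i$ has derivative at least $\frac12$ in a fixed direction of the underlying Euclidean cube.

Suppose that $D_{\mathbf k}$ meets $Q$. For small $\delta$, the image of $Q$ under the extended branch is a graph of slope at most $1/10$ over a subset of a $d$-plane. Transport the function $L\rho_Q1_{D_{\mathbf k}}$ to this plane and extend it by zero. The resulting function $\tilde\rho$ is $C$-Lipschitz, because $g$ expands $C^u$ by at least $2L$ and $\rho_Q$ vanishes on $\partial Q\cup\mathcal S$.

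Take the maximal dyadic cubes $I$ in this plane with side at most $\min(\delta,\inf_I\tilde\rho)$. Their preimages $P\subset Q$, for all $\mathbf k$, are the *children* of $Q$. They have disjoint interiors and cover $Q$ up to a null set, and each $gP$ is a cube. By maximality,
$$c\min\{\delta,L\rho_Q(z)\}\le\ell(gP)\le L\rho_Q(z)\qquad(z\in P). \tag{6.2}$$
In particular $\operatorname{diam}P\le C_N\inf_P\mathsf d$. So for some $C_*=C_*(N)\geq1$,
$$\sup_P\mathsf d\le C_*\inf_P\mathsf d. \tag{6.3}$$

Iterating gives a tree of *nodes* $P\subset Q$, where $g^nP$ is a cube if $P$ has generation $n$. Almost every $z$ lies in the interior of a node $P$ of each generation $n$. Write $\ell_n(z)=\ell(g^nP)$ and $\rho_n(z)=\rho_{g^nP}(g^nz)$. By (F1), (6.1) and (6.2),
$$\mathbb E\big[\ell_{n+1}^{-1/2}\,\big|\,P\big]\le C(N\mathcal K_N/L)^{1/2}\ell_n^{-1/2}+C\delta^{-1/2}.$$
By (1.2), we can fix $N$ so that the coefficient of $\ell_n^{-1/2}$ is at most $\frac12$. Then fix $\delta$. From now on, constants may depend on both.

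It follows that $\mathbb E\,\ell_n^{-1/2}\le C\ell(Q)^{-1/2}$. Choose $\ell_*>0$ so that the conditional expectation above is at most $\frac34\ell_n^{-1/2}$ whenever $\ell_n<\ell_*$. Call a cube *large* if its side is at least $\ell_*$. Using (6.1) for the first bound below, and iterating the factor $\frac34$ for the second, we obtain
$$\Pr\{\rho_n\le t\}+\Pr\{\mathsf d\circ g^n\le t\}\le C\ell(Q)^{-1/2}t^{1/2}, \tag{6.4}$$
$$\Pr\{\ell_k<\ell_*\text{ for all }n\le k\le2n\}\le C\ell(Q)^{-1/2}(3/4)^n. \tag{6.5}$$

Finally, $\ell_{k+1}\le L\rho_k\le L\ell_k$. Hence there is $\varepsilon_->0$ such that, whenever $P$ has generation $n$ and $g^nP$ is large,
$$\mathsf d(g^kz)\ge2\varepsilon_-L^{k-n}\qquad(z\in P,\ 0\le k<n). \tag{6.6}$$

### 6.3 Reference sets

Choose constants in the following order.

1. Take $r_u\ll\varepsilon_-$ and then $\ell_{\mathrm c}\ll\min(r_u,\ell_*)$.
2. Using (6.4), take $\varepsilon$ such that $\Pr(G_\varepsilon)\ge\frac12$ on every cube of side $\ell_{\mathrm c}$.
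3. Put $\varepsilon'=\varepsilon/C_*$ and $\varepsilon''=\varepsilon'/(2C_*)$.
4. Take $r_s\ll\min(\varepsilon'',\ell_{\mathrm c})$ and then $\eta\ll r_s$.

Write $W^s=W^s_{r_s}$. The *core* of a large cube is its concentric subcube of side $\ell_{\mathrm c}$. If $z\in G_{\varepsilon''}$ is within $O(\eta)$ of the core of a large cube, then by transversality $W^s(z)$ meets that cube exactly once, at distance $O(\eta)$ from $z$.

The cores form a totally bounded set in the Hausdorff metric. So there are finitely many large cubes $\tilde W_i$, with cores $W_i$, such that the core of every large cube $Q$ is within Hausdorff distance $\eta$ of some $W_{j(Q)}$.

In the tree of $W_i$, call a node $P$ of generation $n+1$ *dead* if $\sup_P\mathsf d\circ g^n<\varepsilon2^{-n}$. Let $K_i$ be $W_i\cap G_{\varepsilon'}$ with the interiors of all dead nodes removed. It is compact and contains $W_i\cap G_\varepsilon$. By (6.3), almost every point of $W_i\setminus K_i$ lies in the interior of a dead node.

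For a large cube $Q$, let $\mathrm{hol}_Q:K_{j(Q)}\to Q$ be the stable holonomy, and let $K_Q$ be its image. This is a compact subset of $G_{\varepsilon'/2}$ lying in the interior of $Q$. By (F3), $\Pr(K_Q)\ge p_*>0$, uniformly in $Q$.

**Lemma 6.1.** *For a large cube $Q$, the probability that $z\notin K_Q$ while the node of generation $k$ containing $z$ meets $K_Q$ is at most $C\theta^k$.*

*Proof.* We first show that, for some $\kappa>0$,
$$\operatorname{Leb}\{z\in\tilde W_j\setminus K_j:\operatorname{dist}(z,K_j)\le t\}\le Ct^\kappa. \tag{6.7}$$
Points outside $W_j$ contribute $O(t)$. By (6.4), dead nodes of generation greater than $m$ have total measure $O(2^{-m/2})$.

Suppose that $z$ lies in the interior of a dead node of generation $n\le m$ and is within $t$ of $K_j$. Then $z$ is within $2t$ of the boundary of that node, so $\rho_n(z)\le2\|Dg\|_\infty^mt$. By (6.4), such points have measure at most $Cm(\|Dg\|_\infty^mt)^{1/2}$. Taking $m$ to be a small multiple of $\log(1/t)$ proves (6.7).

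Now let $z\notin K_Q$ and $z'\in K_Q$ lie in one node of generation $k$. We may assume that $k$ is so large that $\operatorname{dist}(z,z')\le\eta$. By (6.3), $\mathsf d(g^nz)\ge\varepsilon''2^{-n}$ for $n<k$. By (6.4), the same holds for all $n\geq k$, outside a set of probability $O(2^{-k/2})$. So assume that $z\in G_{\varepsilon''}$.

Slide $z$ and $z'$ along their stable discs to points $\bar z\in\tilde W_j$ and $\bar z'\in K_j$, where $j=j(Q)$. Then $\bar z\notin K_j$, because $z\notin K_Q$. The points $\bar z,\bar z'$ travel together up to time $k$, so (F1) gives $\operatorname{dist}(\bar z,\bar z')\le C2^{-k}$. The lemma follows from (6.7) and (F3). ∎

### 6.4 Returns

Consider the tree of any cube $Q$. For a node $P$ of generation $n$ with $g^nP$ large, put
$$h_P=(g^n|_P)^{-1}\circ\mathrm{hol}_{g^nP},\qquad E_P=h_P(K_{j(g^nP)})\subset\operatorname{int}P.$$
Fix $n_0\ge3$ with $2^{n_0}\ge2C_*$. By induction on the generation, *select* such a node $P$ if $n\ge n_0$ and $P$ is disjoint from $E_{P'}$ for every selected ancestor $P'$.

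The sets $E_P$ of selected nodes are pairwise disjoint. Let $n(z)$ be the generation of the selected node with $z\in E_P$, and put $n(z)=\infty$ if there is none.

**Lemma 6.2.** *For some $c>0$, we have $\mathbb E\,e^{cn(z)}<\infty$ on every cube.*

*Proof.* By (6.5), the generation of the first selected node containing $z$ has an exponential tail.

Condition on a selected node $P$. With probability at least $p_*$, we have $z\in E_P$. Otherwise, let $t$ be the number of generations until the next selected node containing $z$. Lemma 6.1 and (6.5), applied to the large cube $g^nP$, give
$$\Pr\{z\notin E_P,\ t>2k\mid P\}\le C\theta^k,$$
uniformly in $P$. So $\mathbb E[e^{ct}1_{z\notin E_P}\mid P]\le1-p_*/2$ for small $c$. Summing over the number of unsuccessful attempts gives a convergent geometric series. ∎

Define a directed graph on the indices $i$. The edges from $i$ are the selected nodes $P$ in the tree of $W_i$ that are not dead and have no dead ancestor. An edge $P$ of generation $n$ ends at $j(g^nP)$ and carries $R_P=Nn$.

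For a selected node that is not an edge, $E_P\cap K_i=\emptyset$. For an edge $P$ and $z\in E_P$, (6.3) gives $\mathsf d(g^kz)\ge\varepsilon'2^{-k}$ for $k<n$. For $k\ge n$ we have
$$\mathsf d(g^kz)\ge\tfrac12\varepsilon'2^{n-k}\ge\varepsilon2^{-k}.$$
Hence $z\in K_i$. By Lemma 6.2, therefore,
$$K_i=\bigsqcup_{P:\,i\to j}h_P(K_j)\quad\text{up to a null set}. \tag{6.8}$$
Since $n\ge3$ and $\eta\ll r_s$, (F2) also gives
$$g^nW^s(h_Pz)\subset W^s(z)\qquad(z\in K_j). \tag{6.9}$$

Let $x=(P_0,P_1,\dots)$ be an infinite path from $i$. Consider the nested nonempty compact images of $h_{P_0}\circ\dots\circ h_{P_{k-1}}$. By (6.9), any two points of the $k$-th image travel together for at least $k$ steps. By (F1), the images shrink to a point $\iota(x)$. By (6.8), $\iota$ is a bijection from $\Omega_i$ onto a full-measure subset of $K_i$. Let $m_i$ be the pull-back of normalised Lebesgue measure on $K_i$.

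We verify (5.1). Up to normalisation, $J_P$ is the Jacobian of $\mathrm{hol}_{g^nP}$ times that of $(g^n|_P)^{-1}$. Suppose that $x,x'$ share $k$ edges. Then $\iota(x),\iota(x')$ travel together for $k$ steps, and so do their holonomy images.

In the product of (F3), compare the first $k/2$ factors using (F1), and bound the remaining factors using (F3). The logarithm of the Jacobian of $(g^n|_P)^{-1}$ is $B'$-Lipschitz. So $|\log J_P(x)-\log J_P(x')|\le C\theta^k$ for some $\theta<1$. The exponential moment in (5.1) follows from Lemma 6.2.

### 6.5 The models

Choose one vertex $o$ in each strongly connected component that has no edge leaving it. Apply Lemma 5.1 to this component, and take the loops at $o$ as the alphabet. Put $S_x=W^s(\iota(x))$.

By (6.9), $f^{R_a}S_{ax}\subset S_x$. So the nested sets $f^{R_w}S_{wx}$, with $w=y_{-k}\cdots y_{-1}$, shrink to a point $\pi(y,x)\in S_x$. By construction, $f^{R_a}\pi(y,ax)=\pi(ya,x)$.

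The backward orbit of $\pi(y,x)$ consists of blocks, one for each edge $P$ in $y$. Each block is the initial orbit segment of a point $z'\in W^s(z)$, with $z\in E_P\subset G_{\varepsilon'}$. Since $r_s\ll\varepsilon'$, we have $\mathsf d(g^kz')\ge\frac12\mathsf d(g^kz)$. By (6.6), $\pi(y,x)\in G^-_{\varepsilon_-}$.

Fix a future $x^0$ and put $U_y=W^u_{r_u}(\pi(y,x^0))$. The point $\pi(y,x)$ is within $r_u/4$ of $\pi(y,x^0)$ and travels with it for all negative times. By (F2), it lies in $U_y$. The same argument, with distance $r_u/2$, gives $f^{-R_a}U_{ya}\subset U_y$.

The discs $U_y$ and $S_x$ are small and uniformly transverse, and they have bounded curvature. So they meet only once. This proves (M1)–(M3), and (M5) was noted in §6.1. The formula in (M4) defines an ergodic $f$-invariant probability measure $\nu_o$.

It remains to compare these measures with $\nu$. Forward Birkhoff averages of continuous functions on $\overline X$ are constant along stable discs. So Lebesgue-almost every point of $K_o$ is generic for $\nu_o$.

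By the distortion bound in (5.1), a random path has, whatever its history, a uniformly positive chance of reaching a chosen vertex within a bounded number of steps. Hence almost every point of each $K_i$ is generic for some $\nu_o$. By Lemma 6.2 and (F3), so is almost every point of every cube.

Since $C^u$ has a $d$-plane in its interior, $X$ is locally smoothly foliated by cubes. By Fubini's theorem, $\nu$-almost every point is generic for some $\nu_o$. As $\nu$ is invariant, it is a convex combination of the finitely many measures $\nu_o$.

Those $\nu_o$ with positive weight are the ergodic components of $\nu$. Each satisfies $\nu_o\le C\nu$ and has a Bernoulli model. Their suspensions are the ergodic components of $\mu$, and each is exponentially mixing by Theorem C. ∎

## References

[AM] V. Araújo, I. Melbourne, Exponential decay of correlations for nonuniformly hyperbolic flows with a $C^{1+\alpha}$ stable foliation, including the classical Lorenz attractor, *Ann. Henri Poincaré* 17 (2016).

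[AGY] A. Avila, S. Gouëzel, J.-C. Yoccoz, Exponential mixing for the Teichmüller flow, *Publ. Math. IHÉS* 104 (2006).

[BDL] V. Baladi, M. Demers, C. Liverani, Exponential decay of correlations for finite horizon Sinai billiard flows, *Invent. Math.* 211 (2018).

[BL] V. Baladi, C. Liverani, Exponential decay of correlations for piecewise cone hyperbolic contact flows, *Comm. Math. Phys.* 314 (2012).

[BV] V. Baladi, B. Vallée, Exponential decay of correlations for surface semi-flows without finite Markov partitions, *Proc. Amer. Math. Soc.* 133 (2005).

[BBM] P. Bálint, O. Butterley, I. Melbourne, Polynomial decay of correlations for flows, including Lorentz gas examples, *Comm. Math. Phys.* 368 (2019).

[BCST] P. Bálint, N. Chernov, D. Szász, I. P. Tóth, Geometry of multi-dimensional dispersing billiards, *Astérisque* 286 (2003).

[BT] P. Bálint, I. P. Tóth, Exponential decay of correlations in multi-dimensional dispersing billiards, *Ann. Henri Poincaré* 9 (2008).

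[C1] N. Chernov, Statistical properties of piecewise smooth hyperbolic systems in high dimensions, *Discrete Contin. Dyn. Syst.* 5 (1999).

[C2] N. Chernov, Decay of correlations and dispersing billiards, *J. Stat. Phys.* 94 (1999).

[CZ] N. Chernov, H.-K. Zhang, Billiards with polynomial mixing rates, *Nonlinearity* 18 (2005).

[DT] J. De Simoi, I. P. Tóth, An expansion estimate for dispersing planar billiards with corner points, *Ann. Henri Poincaré* 15 (2014).

[D] D. Dolgopyat, On decay of correlations in Anosov flows, *Ann. of Math.* 147 (1998).

[DJ] S. Dyatlov, L. Jin, Dolgopyat's method and the fractal uncertainty principle, *Anal. PDE* 11 (2018).

[KH] A. Katok, B. Hasselblatt, *Introduction to the Modern Theory of Dynamical Systems*, Cambridge Univ. Press, 1995.

[KS] A. Katok, J.-M. Strelcyn, *Invariant Manifolds, Entropy and Billiards; Smooth Maps with Singularities*, Lecture Notes in Math. 1222, 1986.

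[Kh] O. Khalil, Exponential mixing via additive combinatorics, arXiv:2305.00527.

[Ko] A. Korepanov, Rates in almost sure invariance principle for dynamical systems with some hyperbolicity, *Comm. Math. Phys.* 363 (2018).

[L] C. Liverani, On contact Anosov flows, *Ann. of Math.* 159 (2004).

[M] I. Melbourne, Rapid decay of correlations for nonuniformly hyperbolic flows, *Trans. Amer. Math. Soc.* 359 (2007).

[S] *Recent progress in the application of transfer operators to dispersing billiards*, arXiv:2606.10155.

[T] M. Tsujii, Quasi-compactness of transfer operators for contact Anosov flows, *Nonlinearity* 23 (2010).

[TZ] M. Tsujii, Z. Zhang, Smooth mixing Anosov flows in dimension three are exponentially mixing, *Ann. of Math.* 197 (2023).

[Y] L.-S. Young, Statistical properties of dynamical systems with some hyperbolicity, *Ann. of Math.* 147 (1998).
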